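# The diameter of branched polymers in the plane and in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kenyon and Winkler proved that a random branched polymer of $n$ balls in $\mathbb R^3$ has diameter of order $\sqrt n$, and asked for the diameter in the plane. We prove that the planar diameter lies between $n^{1/2+\varepsilon}$ and $n^{1-\varepsilon}$, except with stretched-exponentially small probability. We also extend their upper bound to every dimension $d\ge4$, at the cost of one logarithm.

## 1. Introduction

We use balls of diameter $1$ and identify them with their centres. A *polymer* is a finite set $X\subset\mathbb R^d$, with all mutual distances at least $1$, whose graph of pairs at distance exactly $1$ is connected. Its Euclidean diameter is $D=D_X$.

For each tree on $\{1,\dots,n\}$, put vertex $1$ at the origin, choose the edge vectors independently and uniformly on the unit sphere, and restrict to the event that all distances are at least $1$. Let $\mu_n$ be the sum of these measures over all trees, and let $\mathbb P_n$ be its normalisation. This is the uniform branched polymer of Brydges–Imbrie [2] and Kenyon–Winkler [11].

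**Previous results.** Brydges and Imbrie [2] showed that the total mass $\|\mu_n\|$ is $(n-1)!$ for $d=2$, and also computed it for $d=3$. Kenyon and Winkler [11] gave elementary proofs and showed that $\mathbb E_nD\asymp\sqrt n$ for $d=3$. The three-dimensional two-point function was found in [3]. Mészáros–Postnikov [13] and Helmuth [7] extended the volume formulas to hyperplane arrangements.

These results reduce the polymer to a gas in $d-2$ dimensions. As noted in [3], this reduction gives no information on the size exponent when $d=2$. The planar diameter is Open Problem 3 in the arXiv version of [11]. To our knowledge, the only bounds known for this model when $d\ne3$ are the deterministic ones, $cn^{1/d}\le D<n$. For the related model of lattice trees, the size exponent is numerically about $0.641$ in the plane [9], and is proved to be $1/4$ in high dimensions (see [5]).

**New results.** We improve both planar bounds by a power of $n$.

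**Theorem 1.** *Let $d=2$. There is $\varepsilon>0$ such that, for all sufficiently large $n$,*
$$\mathbb P_n\big(n^{1/2+\varepsilon}\le D\le n^{1-\varepsilon}\big)\ge1-\exp(-n^{\varepsilon}).$$

The same power bounds follow for $\mathbb E_nD$. The lower bound also holds for the combinatorial diameter, which is at least $D$.

**Theorem 2.** *For each $d\ge3$ there are $c,C>0$ such that, for all $n\ge2$ and $t\ge0$,*
$$\mathbb P_n(D\ge t)\le\exp\big(C\log^2n-ct^2/n\big).$$
*In particular, $\mathbb E_nD=O(\sqrt n\log n)$.*

We do not determine the planar exponent or prove that it exists. The exponent $1/2$ in Theorem 2 is sharp for $d=3$, but is not expected to be sharp for $d\ge4$.

**Method.** Cutting a polymer at an edge gives two independent polymers in contact. The edge vector is the normal to their excluded region, so a sum over edge vectors is a flux through the boundary of that region. The same sum telescopes along paths of the tree. Comparing the two descriptions gives estimates that are uniform in the scale. The main one is a Harnack inequality (Section 4): a polymer can be extended along any prescribed corridor at bounded cost. We use it to show that polymers are neither nearly straight (Section 5) nor nearly space-filling (Section 6).

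Cutting and rejoining is classical for lattice trees (see [12]), and our flux identities are related to the Ward identity of [3]. Other borrowed ideas are credited where they are used. Constants $c,C>0$ may change from line to line and never depend on $n$ or on the scales.

## 2. The cutting formula

Write $\#X$ for the number of vertices of $X$, and $\Gamma_X$ for the tree drawn with straight edges. Let $d_X(x)$ be the distance from $x$ to the vertex set, and put $d_X=d_X(0)$. Open balls are denoted by $\mathbb B(x,r)$, and Lebesgue measure by $|\cdot|$. We ignore null sets of nongeneric configurations.

Put $Z_n=\|\mu_n\|/n!$, so that $Z_n=1/n$ in the plane. For $z>0$ define a measure on unlabelled polymers by
$$\Pi=\Pi_z=\sum_{n\ge1}\frac{z^n}{n!}\,\mu_n .$$
Let $\widehat\Pi$ be the image of $\Pi\otimes\mathrm{Leb}$ under $(X,v)\mapsto X+v$. The measure $\Pi$ is rotation invariant, and $\widehat\Pi$ is invariant under all rigid motions. We write $\Pi[f;E]$ for $\int_Ef\,d\Pi$, and similarly for other measures.

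An edge $e$ oriented from $b$ to $a$ has vector $\vec e=a-b$. Deleting it leaves two *sides*, $A_e\ni a$ and $B_e\ni b$. Its *size* is $\min(D_{A_e},D_{B_e})$.

Along an oriented simple path, $B_e$ increases and $A_e$ decreases. The edges of size at most $s$ on the path therefore form an initial and a final subpath, each with displacement at most $s+1$. Hence
$$\Big|\sum_{e\in\text{path},\ \operatorname{size}(e)\le s}\vec e\,\Big|\le2(s+1).\tag{1}$$

The *excluded region* of two polymers is
$$\Omega(A,B)=\bigcup_{a\in A,\ b\in B}\mathbb B(b-a,1).$$
It is the set of $v$ for which the balls of $A+v$ and $B$ overlap. Two intersecting unit segments have a pair of endpoints at distance less than $1$. Thus $v\in\Omega(A,B)$ whenever $\Gamma_A+v$ meets $\Gamma_B$.

**Lemma 3.** *Let $\omega_d$ be the area of the unit sphere, and let $\mathbf n$ be the outward normal of $\Omega$. For nonnegative or absolutely integrable $G$,*
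$$\int\widehat\Pi(dX)\sum_eG(A_e,B_e,\vec e\,)=\frac1{\omega_d}\int\widehat\Pi(dB)\int\Pi(dA)\int_{\partial\Omega(A,B)}G(A+v,B,\mathbf n(v))\,dS(v),$$
*where the sum is over oriented edges. If $G$ is invariant under simultaneous translation of its first two arguments, both hats may be removed.*

*Proof.* A labelled polymer with a marked oriented edge is specified by a splitting of the labels, two labelled polymers $A,B$, vertices $a\in A$ and $b\in B$, and a unit vector $u$. The number of splittings converts $1/n!$ into $1/((\#A)!\,(\#B)!)$.

The translation applied to $A$ is $v=b-a+u$, and non-overlap says exactly that $v\notin\Omega(A,B)$. As $a,b,u$ vary, the admissible $v$ cover $\partial\Omega$ once, up to a null set. The outward normal at $v$ is $u$, and the uniform measure on $u$ becomes $dS/\omega_d$. ∎

In the plane we often take $G=\vec e_2\,g(A_e,B_e)$, where $\vec e_2$ is the vertical component of $\vec e$. The inner integral is then
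$$\int dv_1\sum_I\big(\text{increment of }v_2\mapsto g(A+v,B)\text{ across }I\big),\tag{2}$$
where $I$ runs over the intervals that form the vertical section of $\Omega$ at $v_1$.

## 3. The planar length scale

In Sections 3–6 we take $d=2$ and $0<z<1$. Put $\tau(s)=\tau_z(s)=s^{-1}\Pi_z[D;D>s]$. Note that $\Pi(D>s)\le\tau(s)$.

**Lemma 4.** *For $s\ge1$ we have $\tau(10s)\le\frac32\tau(s)^2$.*

*Proof.* Let $W$ denote vertical extent. Let $g(A,B)$ be the indicator that all of the following hold:

- $D_A>s$ and $D_B>s$;
- the highest vertex of $A\cup B$ is in $A$, and the lowest is in $B$;
- $W(A\cup B)>5s$.

If $W(X)>5s$, the edges with $g(A_e,B_e)=1$ are the edges of size greater than $s$ on the path from the lowest to the highest vertex. By (1), their vertical components sum to at least $W-4s\ge W/5$.

The function $v_2\mapsto g(A+v,B)$ is nondecreasing. So (2) is at most the horizontal extent of $\Omega$, which is at most $D_A+D_B+2$. Lemma 3 gives
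$$\tfrac15\Pi[W;W>5s]\le\frac1{2\pi}\iint_{D_A,D_B>s}2(D_A+D_B)\,d\Pi\,d\Pi\le s\,\tau(s)^2.$$
After a uniform rotation, $W\ge D/2$ with probability at least $2/3$. Hence $\Pi[W;W>5s]\ge\frac{10}3s\,\tau(10s)$, and the lemma follows. ∎

Let $L\ge1$. Every polymer with more than $(2L+1)^2$ vertices has $D>L$. Thus $\tau_z(L)$ increases continuously from $0$ to $\infty$ as $z$ runs through $(0,1)$. Define $z(L)$ and $N(L)$ by
$$\tau_{z(L)}(L)=\frac1{30},\qquad N(L)=\frac1{1-z(L)}.$$
**Until the end of Section 6, $L$ is large, $z=z(L)$ and $N=N(L)$.** We have $\Pi[\#X]=N-1$, and
$$\Pi(D>10^kL)\le20^{-2^k}\qquad(k\ge0),\tag{3}$$
$$\Pi(s<D\le10s)\ge1/600\qquad(1\le s\le L),\tag{4}$$
$$\|\Pi\|\le C\log L,\qquad\Pi[(D+L)^2]\le CL^2\log L.\tag{5}$$

Indeed, (3) follows by iterating Lemma 4. At activity $z(s)$, Lemma 4 gives
$$\Pi_{z(s)}[D;s<D\le10s]\ge s/30-s/60.$$
This proves (4), because $z(s)\le z(L)$. Finally, (5) follows from (3) and $\Pi(D\le L)\le\sum_{n\le(2L+1)^2}1/n$.

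**Lemma 5.** *For every $n$,*
$$\mathbb P_n(D\le L)\le1200N\Big(1+\frac1{1200N}\Big)^{1-n}.$$

*Proof.* Put $u_n=\mathbb P_n(D\le L)$. Apply Lemma 3 to
$$G(A,B,\vec e\,)=\mathbf 1\{\#A+\#B=n,\ D_{A\cup B}\le L\}\sum_{a\in A,\ b\in B}\frac{\vec e\cdot(a-b)}{|a-b|^2}.$$
The edge vectors on the path from $b$ to $a$ sum to $a-b$. So each ordered pair of distinct vertices contributes $1$, and the left side equals $(n-1)u_nz^n$.

On the right side, fix $A,B,a,b$. The set $K=\{v:D_{(A+v)\cup B}\le L\}$ is convex, and it is empty unless $D_A,D_B\le L$. The boundary integral, divided by $2\pi$, is the average over rays from $b-a$ of the number of exits from $\Omega$ minus the number of entries, both counted inside $K$. Exits and entries alternate, so this average is at most $1$. Since $kZ_k=1$, we obtain
$$(n-1)u_n\le\sum_{k=1}^{n-1}u_ku_{n-k}.$$

The polynomial $\Phi(t)=\sum_nu_nt^n$ therefore satisfies $t\Phi'-\Phi\le\Phi^2$ for $t\ge0$. Equivalently, $\kappa(t)=t/\Phi(t)-(1-t)$ is nondecreasing, and $\kappa(0)=0$. By (4),
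$$\frac1{600}\le\sum_n(1-u_n)\frac{z^n}n=\int_0^z\Big(\frac1{1-t}-\frac1{1-t+\kappa(t)}\Big)dt\le N\kappa(z).$$
At $t=1+1/(1200N)$ this gives $t/\Phi(t)\ge1/(1200N)$. Hence $u_nt^{n-1}\le1200N$. ∎

The next three sections prove the following.

**Proposition 6.** *There is $\delta>0$ such that $L^{1+\delta}\le N(L)\le L^{2-\delta}$ for all large $L$.*

*Proof of Theorem 1 from Proposition 6.* Take $\varepsilon$ small in terms of $\delta$. For $L=n^{1/2+\varepsilon}$ we have $N\le n^{1-2\varepsilon}$. Lemma 5 then gives $\mathbb P_n(D\le L)\le Cn\exp(-cn^{2\varepsilon})$.

For $L=(2n)^{1/(1+\delta)}$ we have $N\ge2n$, and hence $z^n\ge1/2$. By (3), $\mathbb P_n(D>10^kL)\le2n\cdot20^{-2^k}$. The largest $k$ with $10^kL\le n^{1-\varepsilon}$ satisfies $2^k\ge n^{2\varepsilon}$ for large $n$. ∎

## 4. A Harnack inequality

We need a standard topological fact.

**Lemma 7.** *If paths $\gamma,\gamma':[0,1]\to\mathbb R^2$ have displacements $p$ and $q$, then the set $\gamma-\gamma'=\{\gamma(t)-\gamma'(u)\}$ has area at least $|\det(p,q)|$.*

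*Proof.* Assume that $p,q$ are independent. The map $(t,u)\mapsto\gamma(t)-\gamma'(u)$ induces a map of tori $\mathbb R^2/\mathbb Z^2\to\mathbb R^2/(\mathbb Zp+\mathbb Zq)$. Straightening the two paths is a homotopy to a homeomorphism. So the map has nonzero degree and is onto. ∎

For an open set $U$, the *$U$-core* of $X$ is the smallest subtree containing all vertices outside $U$. A measurable class $\mathcal E$ of polymers is *$U$-stable* if its members have nonempty $U$-cores and membership depends only on the $U$-core.

Attaching or removing a side contained in $U$ does not change the core. A $U$-stable class is $U'$-stable for every $U'\subset U$. It remains $U$-stable if we impose any further condition on the vertices outside $U$.

**Proposition 8.** *Let $U$ be bounded, open and connected. Let $U_0\subset U$ be compact, and let $U_1\subset U$ be open and nonempty. There is $C=C(U,U_0,U_1)$ such that, for $C\le s\le L$ and every $sU$-stable class $\mathcal E$,*
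$$\widehat\Pi(\mathcal E,\ X\cap sU_0\ne\emptyset)\le C\,\widehat\Pi(\mathcal E,\ X\cap sU_1\ne\emptyset).$$

*Proof.* We first prove a one-step estimate. Let $1\le s\le L$, $Q=\mathbb B(0,200s)$ and $t=99.8s$. We claim that every $Q$-stable class $\mathcal E$ satisfies
$$\widehat\Pi(\mathcal E,\ t\le d_X\le100s)\le C\,\widehat\Pi(\mathcal E,\ d_X<t).\tag{6}$$
Let $H(x)=(t-|x|)_+^2$, and let $p(A)$ be the vertex of $A$ nearest to the origin. Apply Lemma 3 to
$$G(A,B,\vec e\,)=\mathbf 1\{B\in\mathcal E,\ d_B\ge t,\ s<D_A\le10s\}\ \vec e\cdot\nabla H(p(A)).$$
This is integrable because $\Pi[(\#X)^2]<\infty$.

*The left side.* Suppose that an edge $e$ of $X$ contributes. Then $d_{A_e}<t$, so $A_e\subset Q$, $X\in\mathcal E$ and $p(A_e)=p(X)$. Fix a vertex $o$ of $X$ outside $Q$. Every contributing edge lies on the oriented path from $o$ to $p(X)$.

Along this path, each of the conditions $d_{B_e}\ge t$, $D_{A_e}>s$ and $D_{A_e}\le10s$ is monotone. The last one implies $B_e\in\mathcal E$. So the contributing edges are consecutive, and their sum has length at most $10s+1$. Also $|\nabla H(p(X))|\le2(10s+1)$, because $A_e$ touches $B_e$. The left side is therefore at most $Cs^2\,\widehat\Pi(\mathcal E,d_X<t)$.

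*The right side.* Fix $A,B$ as in the indicator. For $v\in\overline\Omega$, every vertex of $A+v$ has modulus at least $t-10s-1\ge2t/3$. For $2t/3\le|x|<t$ we have
$$\Delta H(x)=2-2(t-|x|)/|x|\ge1.$$
Divide the $v$-plane into the polygons $V_a=\{v:p(A+v)=a+v\}$, $a\in A$. Apply the divergence theorem to $\nabla H(a+v)$ on each $\Omega\cap V_a$. On crossing from $V_a$ to $V_{a'}$, the function $H(a+v)-H(a'+v)$ passes from nonnegative to nonpositive values. So the interface terms are nonpositive, and
$$\int_{\partial\Omega}\mathbf n\cdot\nabla H(p(A+v))\,dS\ \ge\ \big|\{v\in\Omega:d_{A+v}<t\}\big|.\tag{7}$$

Now suppose also that $d_B\le100s$, and put $b=p(B)$. Choose $a,a'\in A$ with $|a'-a|=D_A$. Let $\gamma\subset\Gamma_B$ and $\gamma'\subset\Gamma_A$ be paths starting at $b$ and $a$, each stopped on first reaching distance $s/10$ from its start. Every $v\in\gamma-\gamma'$ lies in $\Omega$ and satisfies $|a+v-b|\le s/5$.

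If the angle between $a'-a$ and $-b$ is at most $\pi/6$, then $|b+a'-a|\le|b|-D_A/2$. In that case every $v\in\gamma-\gamma'$ satisfies
$$|a'+v|\le100s-s/2+s/5<t.$$
The angle condition holds on an interval of rotations of $A$ of length $\pi/3$. By Lemma 7, the average of (7) over rotations of $A$ is therefore at least $cs^2$. By (4), the right side of Lemma 3 is at least $cs^2\,\widehat\Pi(\mathcal E,t\le d_X\le100s)$. This proves (6).

*Chaining.* Let $100\le\rho\le100L$, and let $\mathcal E$ be $\mathbb B(y,2\rho)$-stable. If $|y-y'|\le\rho/500$, then (6) gives
$$\widehat\Pi(\mathcal E,\ d_X(y)\le\rho)\le C\,\widehat\Pi(\mathcal E,\ d_X(y')\le\rho).$$
In the setting of the proposition, take $\rho=\eta s$ with $\eta$ small in terms of $U,U_0,U_1$. Cover $sU_0$ by boundedly many discs of radius $\rho$. Join each of them to a disc inside $sU_1$ by boundedly many steps of length at most $\rho/500$, keeping the doubled discs inside $sU$. Applying the last inequality along these chains proves the proposition. ∎

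## 5. Proof that $N\ge L^{1+\delta}$

Define
$$F_r(X)=\big|X+[-r/2,r/2]^2\big|,\qquad F(r)=\Pi[F_r].$$
For integers $k\ge1$ we have $F_{kr}\le k^2F_r$.

We use Jones's travelling salesman theorem [10]: for every compact connected $\Gamma\subset\mathbb R^2$,
$$\sum_S\frac{\operatorname{width}(\Gamma\cap3S)^2}{\operatorname{side}(S)}\le C\operatorname{length}(\Gamma).\tag{8}$$
Here $S$ runs over dyadic squares, $3S$ is the concentric square of triple side, and the width of a set is the least width of a strip containing it. The idea of turning non-flatness into a power gain through (8) comes from Bishop, Jones, Pemantle and Peres [1].

Let $r$ range over powers of $4$ in $[r_0,L/50]$, where $r_0$ is a large fixed power of $4$. Put
$$\ell(r)=r^{-1}\,\Pi[F_r;D>50r].$$
Let $\mathcal E_r$ be the class of polymers with a vertex in $\mathbb B(0,r)$ and a vertex outside $\mathbb B(0,25r)$. Then $\widehat\Pi(\mathcal E_r)\ge r\ell(r)$. Let $\mathcal E'_r$ be the subclass whose members also have vertices in $\mathbb B((10r,0),r)$ and in $\mathbb B((0,20r),r)$.

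Every member of $\mathcal E_r$ has vertices in $\{9r\le|x|\le11r\}$ and in $\{19r\le|x|\le21r\}$. Apply Proposition 8 in the annulus $8r<|x|<12r$, and then in the disjoint annulus $18r<|x|<22r$. This gives
$$\widehat\Pi(\mathcal E'_r)\ge c\,r\,\ell(r).\tag{9}$$

Fix one of our scales $\rho$ and a polymer $X$. Let $\Gamma$ be the union of the boundaries of the closed squares of the grid $\rho\mathbb Z^2$ that meet $\Gamma_X$. This set is connected, passes within distance $\rho$ of every vertex, and has length at most $CF_\rho(X)/\rho$.

Suppose that $r\ge4\rho$, and that a dyadic square $S$ of side $16r$ has centre $x$ with $X-x\in\mathcal E'_r$. The triangle with vertices $(0,0)$, $(10r,0)$, $(0,20r)$ has width greater than $8r$. The set $(\Gamma\cap3S)-x$ comes within $2r$ of each of these vertices, so its width is at least $4r$. Thus $S$ contributes at least $r$ to (8). Averaging over translations of the dyadic grid gives
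$$\sum_{r\ge4\rho}r^{-1}\big|\{x:X-x\in\mathcal E'_r\}\big|\le CF_\rho(X)/\rho.$$
The left side vanishes unless $D_X>50\rho$. Integrating against $\Pi$ and using (9), we get $\sum_{r\ge4\rho}\ell(r)\le C\ell(\rho)$.

The sums $\Sigma(\rho)=\sum_{r\ge\rho}\ell(r)$ therefore satisfy $\Sigma(\rho)\ge(1+c)\Sigma(4\rho)$. At the largest scale, (4) gives $\ell(r)\ge r/600\ge cL$. Hence, for some $\delta_1>0$,
$$cL^{1+\delta_1}\le\Sigma(r_0)\le C\ell(r_0)\le C\,\Pi[\#X]\le CN.$$
This proves the lower bound in Proposition 6.

## 6. Proof that $N\le L^{2-\delta}$

We show that $F(r)$ must grow by a power of $L$ between $r=1$ and $r=L$. The cutting formula bounds $F(r)$ by a multiple of its increment, plus an error coming from near-contacts between two large polymers. The Harnack inequality then shows that this error is small.

Let $\nu=\widehat\Pi\otimes\Pi$. This is a measure on pairs $(A,B)$ of polymers that may overlap. Define
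$$m=\min(D_A,D_B),\qquad Y_s=\{x:10s\le\max(d_A(x),d_B(x))\le80s\}.$$
A *crossing* is a common point of an edge of $A$ and an edge of $B$. Its *size* is the smaller of the sizes of the two edges, each computed in its own polymer. Let $\chi=\chi(A,B)$ be the largest size of a crossing, with $\chi=0$ if there is none.

### 6.1. An inequality for the area

**Lemma 9.** *For $T\ge r\ge1$,*
$$F(r)\le C\,\frac Tr\,\big(F(r)-F(r/2)\big)+Cr^{-2}\,\nu\big[\,|Y_{r/40}|\,;\ \chi=0,\ m>T\big].$$

*Proof.* Let $\psi$ equal $1$ on $[0,r]$ and $0$ on $[2r,\infty]$, and be linear in between.

Given a finite set $X$ and $u\in\mathbb R$, list its points in the strip $|x_1-u|\le r/2$ as $p_1,\dots,p_k$, with heights $y_1<\dots<y_k$. Define the gaps $t_j=y_{j+1}-y_j$, with $t_0=t_k=\infty$. Put
$$f_j=\psi(t_{j-1})-\psi(t_j),\qquad n_u=\#\{1\le j\le k:t_j>r\}.$$
Then
$$\sum_jf_j=0,\qquad\sum_j|f_j|\le2n_u,\qquad\sum_jf_jy_j=\sum_{j=1}^{k-1}t_j\psi(t_j).$$
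The vertical section of $X+[-r/2,r/2]^2$ at $u$ has length
$$\sum_{j=1}^k\min(t_j,r)\le rn_u+\sum_jf_jy_j.$$
The section of $X+[-r/4,r/4]^2$ has length at most $\sum_{j=1}^k\min(t_j,r/2)$. Hence
$$\int n_u\,du\le\frac2r\big(F_r(X)-F_{r/2}(X)\big).\tag{10}$$

For $X=A\cup B$, put $g_u(A,B)=\sum_{p_j\in A}f_j$ and $g=\int g_u\,du$. The function $g$ is translation invariant. If $X$ is a polymer, expand each $y_j$ along the path to $p_j$ from a fixed vertex. Since $\sum_jf_j=0$, this gives
$$\sum_jf_jy_j=\frac12\sum_e\vec e_2\,g_u(A_e,B_e).$$
By (1), the edges of size at most $T$ contribute at most $2(T+1)\sum_j|f_j|$. Therefore
$$F_r(X)\le CT\int n_u\,du+\frac12\sum_{\operatorname{size}(e)>T}\vec e_2\,g(A_e,B_e).\tag{11}$$

We bound the integral of the last sum by Lemma 3 and (2). Fix $A,B,u,v_1$, and regard $g_u(A+v,B)$ as a function of $v_2$. It has three properties.

- It vanishes when $|v_2|$ is large.
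- It jumps only when a point of $A+v$ passes the height of a point of $B$. The jump is $2-\psi(t)-\psi(t')\ge0$, where $t,t'$ are the two neighbouring gaps.
- Between jumps, its derivative is almost everywhere $-h_u/r$. Here $h_u$ counts the gaps of length in $(r,2r)$ with one endpoint in $A+v$ and the other in $B$.

Its total increment across the section of $\Omega$ is minus its total increment across the complement. This is at most $r^{-1}\int h_u\mathbf 1\{v\notin\Omega\}\,dv_2$.

Consider a gap counted by $h_u$, and a point $(u,y)$ with $y$ within $r/4$ of the middle of the gap. Its distances to $A+v$ and to $B$ both lie in $[r/4,2r]$. Consequently $\frac r2\int h_u\,du\le|Y_{r/40}(A+v,B)|$. So (2) is at most
$$2r^{-2}\int_{\Omega^c}|Y_{r/40}(A+v,B)|\,dv.$$
There are no crossings when $v\notin\Omega$. Integrating (11) and using (10) proves the lemma. ∎

### 6.2. Turning a near-contact into a crossing

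Two polymers may come close in many places. The next lemma controls the number of such places by creating a crossing at one of them. The place can then be recovered from the new pair. Below, $s_0$ is a large absolute constant.

**Lemma 10.** *For $s_0\le s\le L$ and $201s<a<b\le\infty$,*
$$\nu\big[\,|Y_s|\,;\ \chi\le s/2,\ a\le m\le b\big]\le Cs^2\,\nu\big(s/2<\chi\le201s,\ a-201s\le m\le b+201s\big).$$

*Proof.* Write $\widehat\Pi^2=\widehat\Pi\otimes\widehat\Pi$. For any class $\mathcal F$ of pairs, Fubini's theorem gives
$$\widehat\Pi^2(\mathcal F)=\int\big|\{x:(A-x,B-x)\in\mathcal F\}\big|\,d\nu.\tag{12}$$
Let $Q=\mathbb B(0,100s)$, and write $A^\circ,B^\circ$ for the $Q$-cores. Let $\mathcal E$ be the class of pairs with nonempty cores such that
$$\chi(A^\circ,B^\circ)\le s/2,\qquad a-201s\le m(A^\circ,B^\circ)\le b.$$
Attaching branches contained in $Q$ to a tree increases its diameter by at most $200s+1$. Passing to a subtree cannot increase edge sizes. Hence $\mathcal E$ contains $\{\chi\le s/2,\ a\le m\le b\}$. By (12) and the symmetry between $A$ and $B$, the left side of the lemma is at most
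$$2\,\widehat\Pi^2(\mathcal E,\ 10s\le d_A\le80s,\ d_B\le80s).\tag{13}$$

*Step 1: extend $B$ to the centre.* For fixed $A$, the condition $(A,B)\in\mathcal E$ is $Q$-stable in $B$. By Proposition 8, at the cost of a constant factor we may replace $d_B\le80s$ in (13) by $d_B<s/10$.

*Step 2: extend $A$ across $B$.* Fix $B$ with $d_B<s/10$ and nonempty core. Consider the connected open set
$$U=\big(\mathbb B(0,100)\setminus[-5,5]^2\big)\cup\big((-6,4)\times(1,2)\big).$$
It consists of an annular region and a dead-end corridor leading into the central square. The class of $A$ with $(A,B)\in\mathcal E$ and no vertex in $[-5s,5s]^2\setminus sU$ is $sU$-stable. Let $\mathcal A_1$ be the subclass whose members have a vertex in $(3s,4s)\times(s,2s)$. Define $\mathcal A_2,\mathcal A_3,\mathcal A_4$ by rotating the corridor and this target through multiples of $\pi/2$. Proposition 8, with $U_0=\{10\le|x|\le80\}$, gives
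$$\widehat\Pi(\mathcal A_i)\ge c\,\widehat\Pi\big(A:(A,B)\in\mathcal E,\ 10s\le d_A\le80s\big),\qquad i=1,\dots,4.$$

Each $A\in\mathcal A_1$ contains a simple path from the target to a vertex outside $Q$. This path must follow the corridor, so it crosses $[-2s,2s]\times[s,2s]$ lengthwise. Its edges that meet this rectangle have size greater than $s/2$, since one side reaches the target and the other leaves $Q$.

Similarly, $B$ contains a simple path from $\mathbb B(0,s/10)$ to a vertex outside $Q$. Its edges that meet $[-2s,2s]^2\setminus(-s,s)^2$ have size greater than $s/2$.

For any choice of $A_i\in\mathcal A_i$, $i=1,\dots,4$, the four lengthwise paths together separate $(-s,s)^2$ from infinity. So $\chi(A_i,B)>s/2$ for at least one $i$. It follows that, for some $i$, *every* $A\in\mathcal A_i$ has $\chi(A,B)>s/2$; otherwise we could choose a counterexample from each class. Integrating over $B$, we find that (13) is at most
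$$C\,\widehat\Pi^2(\mathcal E,\ \chi>s/2).\tag{14}$$

*Step 3: recover the location.* Let $(A,B)\in\mathcal E$, and consider any crossing of size greater than $s/2$. There are two possibilities.

- One of its two edges is not in the corresponding core. That edge has a side contained in $Q$.
- Both edges are in the cores. Then one of them has, within its core, a side of diameter at most $s/2$. That side is enlarged by attaching branches in $Q$, so it has a vertex within distance $1$ of $Q$.

In both cases the crossing has size at most $201s$ and lies in $\mathbb B(0,102s)$. We also have $a-201s\le m(A,B)\le b+201s$.

Now apply (12) to (14). The integrand vanishes unless $(A,B)$ belongs to the event on the right side of the lemma. For such a pair, fix one crossing of size greater than $s/2$. Every admissible $x$ lies within $102s$ of it. So the integrand is at most $Cs^2$. ∎

Put $w(R)=\Pi(R/2\le D\le3R)$.

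**Lemma 11.** *There is $\alpha>0$ such that, for $s\ge s_0$ and $2000s\le R\le L$,*
$$s^{-2}\,\nu\big[\,|Y_s|\,;\ \chi=0,\ R\le m\le2R\big]\le C(s/R)^\alpha\,w(R)F(R),$$
$$s^{-2}\,\nu\big[\,|Y_s|\,;\ \chi=0,\ m\ge R\big]\le C(s/R)^\alpha\,L^2\log^2L.$$

*Proof.* Let $J$ be $[R,2R]$ or $[R,\infty)$, respectively. Put $\sigma_k=1000^ks$, and let $k_*\ge1$ be the largest index with $\sigma_{k_*}\le R/2$. Let $J_k$ be the closed $\sigma_k$-neighbourhood of $J$, and put
$$q_k=\nu(0<\chi\le\sigma_k/2,\ m\in J_k).$$
By Lemma 10, the quantity to be bounded is at most $Cq_1$.

A crossing forces an overlap, so
$$q_k\le\iint_{m\in J_k}|\Omega(A,B)|\,d\Pi\,d\Pi.$$
Since $|\Omega|\le(D_A+D_B+2)^2$, (5) gives $q_k\le CL^2\log^2L$. If $D_A\le3R$, then $|\Omega|\le F_{8R}(B)\le64F_R(B)$, and the same holds with $A$ and $B$ exchanged. So for $J=[R,2R]$ we also have $q_{k_*}\le Cw(R)F(R)$.

If $\chi>0$, the unbounded $1$-Lipschitz function $\max(d_A(\cdot),d_B(\cdot))$ is at most $1$ somewhere. It therefore takes the value $40\sigma_k$, and so $|Y_{\sigma_k}|\ge\sigma_k^2$. Lemma 10 at scale $\sigma_k$ now gives, for $1\le k<k_*$,
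$$q_k\le C\,\nu(\sigma_k/2<\chi\le\sigma_{k+1}/2,\ m\in J_{k+1})\le C(q_{k+1}-q_k).$$
Thus $q_k\le\frac C{C+1}q_{k+1}$. Iterating gives $q_1\le C(s/R)^\alpha q_{k_*}$. ∎

### 6.3. Choosing a scale

Let $M=\lfloor\log_2L\rfloor$, $a_j=F(2^j)$ and $w_j=w(2^j)$. The sequence $a_j$ is nondecreasing. The discs of a polymer are disjoint, so together with (5) we have
$$a_0\ge\tfrac\pi4(N-1),\qquad a_M\le CL^2\log L,\qquad\sum_jw_j\le CM.$$

Fix an integer $K\ge6$, and let $M/4\le j\le M/2$. Apply Lemma 9 with $r=2^j$ and $T=2^{j+K}$. Split the range of $m$ into dyadic intervals up to $2^M$ and the interval $[2^M,\infty)$, and apply Lemma 11 to each. For large $L$ this gives
$$a_j\le C_*2^K(a_j-a_{j-1})+C_*\sum_{k=j+K}^{M-1}2^{-\alpha(k-j)}w_ka_k+C_*L^{2-\alpha/2}\log^2L,\tag{15}$$
where $C_*\ge1$ does not depend on $K$.

Suppose that $N>L^{2-\delta}$. For large $L$ we then have $\log_2(a_M/a_0)\le2\delta M$. Put $\eta=2^{-K}/(4C_*)$. Call $j\in[M/4,M/2]$ *bad* in any of the following cases.

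1. $a_j-a_{j-1}>\eta a_j$. Then $\log_2(a_j/a_{j-1})>\eta$, so there are at most $2\delta M/\eta$ such indices.

2. $a_k>2^{\alpha(k-j)/2}a_j$ for some $k\in(j,M]$. Choosing greedily from the left, we cover these indices by disjoint intervals $[j,k)$ with this property. Their total length is at most $4\delta M/\alpha$.

3. $\sum_{k\ge j+K}2^{-\alpha(k-j)/2}w_k>1/(4C_*)$. Summing over $j$ shows that there are at most $C2^{-\alpha K/2}M$ such indices.

Choose $K$ large, and then $\delta<\alpha/4$ small, so that fewer than $M/8$ indices are bad. At an index that is not bad, each of the first two terms on the right of (15) is at most $a_j/4$. Therefore
$$cL^{2-\delta}\le a_0\le a_j\le2C_*L^{2-\alpha/2}\log^2L,$$
which is false for large $L$. This completes the proofs of Proposition 6 and Theorem 1. ∎

## 7. Proof of Theorem 2

Fix $d\ge3$. Constants may now depend on $d$. The first lemma adapts an argument of Janse van Rensburg [8] for lattice trees.

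**Lemma 12.** *There is $z_c\in(0,\infty)$ such that $e^{-C\log^2(2n)}\le Z_nz_c^n\le8n$ for all $n\ge1$.*

*Proof.* The area of $\partial\Omega(A,B)$ is at most $\omega_d\,\#A\,\#B$. It is at least $\omega_d$, by the isoperimetric inequality. So Lemma 3 gives
$$Z_kZ_n\le2(k+n)Z_{k+n}.\tag{16}$$
Also $Z_1=1$, and $Z_n\le n^{n-2}/n!\le e^n$ by Cayley's formula.

We use the de Bruijn–Erdős lemma [4]: if $x_{k+n}\le x_k+x_n+\varphi(k+n)$, with $\varphi$ positive and increasing and $\sum\varphi(n)/n^2<\infty$, then $x_n/n$ has a limit in $[-\infty,\infty)$. Hence $1/z_c=\lim Z_n^{1/n}$ exists and lies in $(0,e]$. By (16), $b_n=Z_n/(8n)$ satisfies $b_{2n}\ge b_n^2$. So $b_n^{1/n}\le1/z_c$, which is the upper bound.

Degrees in a polymer are bounded by a constant $\Delta$. In a rooted polymer with more than $k\ge1$ vertices, some descendant subtree has between $k/\Delta$ and $k$ vertices. To find it, take a minimal descendant subtree with more than $k$ vertices, and then its largest child subtree. Repeating this, we can remove exactly $n$ vertices from a polymer of order $2n$ by cutting off $p\le C\log(2n)$ branches in succession.

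There are at most $n^p$ choices for their orders $n_1,\dots,n_p$. By Lemma 3 and (16), each choice contributes to $Z_{2n}$ at most
$$(2n)^{2p}Z_n\prod_iZ_{n_i}\le(2n)^{3p}Z_n^2.$$
Thus $Z_{2n}\le e^{C\log^2(2n)}Z_n^2$. Iterating along $n,2n,4n,\dots$ gives $-n\log z_c\le\log Z_n+C\log^2(2n)$. ∎

**Projection.** Let $y_1=0,y_2,\dots,y_n$ be the projections of the centres to $\mathbb R^{d-2}$. Normalise Lebesgue measure on $\mathbb R^{d-2}$ so that the unit ball has volume $1$. The dimensional reduction formula [2, 11] says that, under $\mu_n$, these projections have density
$$\phi(y_1,\dots,y_n)=(-1)^{n-1}\sum_H(-1)^{\#\text{edges}(H)}\ \ge0.$$
The sum is over connected spanning subgraphs $H$ of the graph $\{ij:|y_i-y_j|<1\}$.

To obtain this form from [11], note that a uniform unit vector in $\mathbb R^d$ projects to a uniform point of the unit ball of $\mathbb R^{d-2}$, and the remaining angle is uniform and independent. The remaining two coordinates form a planar $G$-polymer for the graph above, whose normalised volume is $\phi$.

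Deleting vertex $1$ from $H$ gives
$$\phi(y_1,\dots,y_n)=\sum_{\mathcal P}\prod_{S\in\mathcal P}\phi(y_S)\,\mathbf 1\{\operatorname{dist}(y_1,y_S)<1\},\tag{17}$$
where $\mathcal P$ runs over the partitions of $\{2,\dots,n\}$.

**A recursion.** Let $\theta=(y,V)$, where $y$ is a point and $V$ a Borel subset of $\mathbb R^{d-2}$. For $z<z_c$ put
$$\rho_z(\theta)=\sum_{n\ge1}\frac{z^n}{(n-1)!}\int_{V^{n-1}}\phi(y,y_2,\dots,y_n)\,dy_2\cdots dy_n.$$
With $\theta_0=(0,\mathbb R^{d-2})$, we have $z\le\rho_z(\theta)\le\rho_z(\theta_0)=\sum_nnZ_nz^n<\infty$.

Root each block in (17) at its point $y'$ nearest to $y$. The exponential formula gives
$$\rho_z(\theta)=z\exp\int_{V\cap\mathbb B(y,1)}\rho_z(\theta')\,dy',\qquad\theta'=\big(y',\ V\setminus\mathbb B(y,|y'-y|)\big).\tag{18}$$
This is the negative-activity form of the recursion of Michelen and Perkins [14]. The estimate that follows is a continuum version of the square-root correlation decay of Harvey, Srivastava and Vondrák [6].

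Define the positive operator
$$\mathcal Mf(\theta)=\int_{V\cap\mathbb B(y,1)}\rho_z(\theta')f(\theta')\,dy'.$$
Let $p_k(\theta)$ be the fraction of $\rho_z(\theta)$ that comes from configurations with a point at distance at least $k$ from $y$. For $k\ge1$, some block of such a configuration has a point at distance at least $k-1$ from its root. Marking that block in the exponential formula gives $p_k\le\mathcal Mp_{k-1}$. Also $p_0=1$.

Let $0<\eta\le1/2$, $z=z_ce^{-2\eta^2}$ and $z'=z_ce^{-\eta^2}$. The function $f=\rho_{z'}/\rho_z-1$ satisfies $f\ge z'/z-1\ge\eta^2$. By (18),
$$\mathcal Mf=\log(1+f)-\eta^2\le(1-\eta)f.$$
The inequality holds because the maximum of $\log(1+x)-(1-\eta)x$ over $x\ge0$ is $-\log(1-\eta)-\eta\le\eta^2$. It follows that $p_k\le\eta^{-2}e^{-\eta k}f$.

Evaluate at $\theta_0$ and keep only the term of order $n$. With the upper bound in Lemma 12, this gives
$$nZ_nz^n\,\mathbb P_n\big(\max_i|y_i|\ge k\big)\le\eta^{-2}e^{-\eta k}\rho_{z'}(\theta_0)\le C\eta^{-8}e^{-\eta k}.$$
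For an integer $1\le k\le n$, choose $\eta=k/(4n)$. The lower bound in Lemma 12 yields
$$\mathbb P_n\big(\max_i|y_i|\ge k\big)\le\exp\big(C\log^2(2n)-k^2/(8n)\big).$$
For $k>n$ the probability is zero.

If $D\ge t$, some coordinate of some centre has absolute value at least $t/(2\sqrt d)$. Rotation invariance and a union bound over the $d$ coordinates give the tail bound of Theorem 2. Integrating it gives $\mathbb E_nD=O(\sqrt n\log n)$. ∎
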